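# The mean-field limit of Newton's N-body problem for cold data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ point masses under Newtonian attraction, without cutoff or noise, in the monokinetic regime. For separated and equidistributed initial positions we derive the attractive pressureless Euler–Poisson equations on a time interval independent of $N$. For positions near a deformed lattice, the derivation holds as long as the limit solution is regular. In general the restriction on time cannot be removed. We construct admissible data with equal masses whose evolution is global and free of collisions and follows the Euler–Poisson flow up to a time $t_*$, after which the entire mass is at infinity in the limit. In particular, the Duerinckx–Serfaty theorem for Coulomb repulsion is false for gravity.

## 1 Introduction

Self-gravitating dust is the standard continuum model for cold dark matter before its streams cross. We ask whether it is the limit of the classical $N$-body problem. Let $\mathbb X$ be $\mathbb R^3$ or $\mathbb T^3$. For masses $m_i>0$ with $\sum_i m_i=1$, consider
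$$\dot X_i=V_i,\qquad \dot V_i=\sum_{j\ne i}m_jK(X_i-X_j),\qquad (X_i,V_i)(0)=(X_i^0,V_i^0).\tag{1.1}$$
Here $K=-\nabla\Phi$, with $\Phi=-1/|x|$ on $\mathbb R^3$ and $\Delta\Phi=4\pi(\delta_0-1)$ on $\mathbb T^3$. If the initial velocities follow a profile $w_0$, the expected limit is
$$\partial_t\rho+\operatorname{div}(\rho w)=0,\qquad \partial_tw+w\cdot\nabla w=K*\rho,\qquad(\rho,w)(0)=(\rho_0,w_0).\tag{1.2}$$
This is the monokinetic form of the gravitational Vlasov–Poisson equation.

Mean-field limits for Newton's equations go back to [BH77, Dob79] for Lipschitz forces. They are known for mild singularities [HJ15], with an $N$-dependent cutoff [LP17], for the planar Coulomb force [DJ26], and for sub-Coulomb forces in three dimensions [NN26]. For the exact three-dimensional force, Duerinckx and Serfaty [Ser20, Appendix] proved the monokinetic limit in the *repulsive* case; see [CC21, BP26] for extensions. Their modulated energy is coercive only for that sign. To our knowledge, neither a derivation of (1.2) from (1.1) nor a counterexample was available.

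The closest results without a sign condition concern first-order systems. Goodman, Hou and Lowengrub [GHL90, HL90] proved convergence of the point vortex method for lattice data. Nguyen and Serfaty [NS26] treat singular, possibly attractive, forces through a multiscale metric, and they exhibit collisions in finite time.

Our starting point is the idea by which Höfer, Mecherbet and Schubert [HMS25] derived the monokinetic Vlasov–Stokes equations: for monokinetic data, a Lipschitz bound on the ambient field controls relative velocities, and hence all mutual distances. We extend this idea to the Newtonian singularity. It then yields both convergence and a counterexample.

### 1.1 Notation

We fix $\alpha,\gamma\in(0,1)$ and a solution of (1.2) on $[0,T]$ such that
$$\rho,\ \nabla w\in L^\infty(0,T;C^\alpha(\mathbb X)),$$
where $\rho_0$ is a compactly supported probability density. The $C^\alpha$ norm includes the supremum norm. The flow $Y_t$ of $w$ satisfies
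$$\rho_t=Y_t\#\rho_0,\qquad \ddot Y_t=(K*\rho_t)\circ Y_t .$$
It is bi-Lipschitz with constant $\Lambda=\exp\int_0^T\|\nabla w\|_\infty\,dt$, and $\nabla Y_t$ is bounded in $C^\alpha$. We set
$$f^N=\sum_im_i\delta_{(X_i,V_i)},\qquad f=\rho(dx)\otimes\delta_{w(x)}(dv),$$
and write $\mathcal W_p$ for the Wasserstein distances. Objects on $\mathbb T^3$ are identified with their periodic extensions.

Each particle carries a label $a_i\in\mathbb X$, and $h\in(0,1]$ denotes the particle spacing. We put $\mu_0=\sum_im_i\delta_{a_i}$ and $d_{ij}=h+|a_i-a_j|$. For a family $\xi=(\xi_i)$ of vectors, let
$$\|\xi\|=\sup_i\frac{|\xi_i|}{h^\gamma}+\sup_{i,j}\frac{|\xi_i-\xi_j|}{h^\gamma d_{ij}^{1-\gamma}}.\qquad\text{Note that}\quad\|\xi\|\le\frac3h\sup_i|\xi_i|.\tag{1.3}$$

### 1.2 Main results

For a constant $M$ independent of $N$, we assume
$$|a_i-a_j|\ge h\quad(i\ne j),\qquad |a_i|\le M\ \text{ if }\mathbb X=\mathbb R^3,\tag{H1}$$
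$$\Big|\int\phi\,d(\mu_0-\rho_0)\Big|\le M\,r^4\Big(\frac hr\Big)^\gamma\|\nabla\phi\|_\infty,\tag{H2}$$
$$\|X^0-a\|\le\tfrac1{32},\qquad\|V^0-w_0(a)\|\le M.\tag{H3}$$
Condition (H2) is required for all $r\in[h,1]$ and all Lipschitz $\phi$ supported in a ball of radius $r$.

**Theorem 1.1.** *Assume* (H1)–(H3). *There are $T^*\in(0,T]$ and $C$, depending only on $M$, $\gamma$ and $(\rho,w)$, such that the solution of* (1.1) *exists on $[0,T^*]$ and satisfies*
$$\mathcal W_1(f^N(t),f(t))+\sup_i\big(|X_i-Y_t(a_i)|+|V_i-\dot Y_t(a_i)|\big)\le Ch^\gamma,\tag{1.4}$$
$$|X_i(t)-X_j(t)|\ge C^{-1}|a_i-a_j|.\tag{1.5}$$

For the second result, write $\rho_0=\Psi\#\bar\rho$, where $\Psi$ is bi-Lipschitz and $\nabla\Psi,\bar\rho\in C^\alpha$. On $\mathbb T^3$ we require that $\Psi$ commutes with integer translations and that the mesh size $\varepsilon$ below satisfies $1/\varepsilon\in\mathbb N$. *Lattice labels* are given by
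$$a_p=\Psi(\varepsilon p),\qquad m_p=\int_{\varepsilon p+[-\varepsilon/2,\varepsilon/2)^3}\bar\rho,\qquad p\in\mathbb Z^3,\qquad h=\frac{\varepsilon}{\operatorname{Lip}(\Psi^{-1})}.\tag{1.6}$$
Points of zero mass are discarded.

**Theorem 1.2.** *For lattice labels there are $\theta_0>0$ and $C$, independent of $\varepsilon$, such that* (1.4) *and* (1.5) *hold on all of $[0,T]$ whenever*
$$h+\|X^0-a\|+\|V^0-w_0(a)\|\le\theta_0.$$

**Theorem 1.3.** *Let $\mathbb X=\mathbb R^3$ and let $t_*>0$ be sufficiently small. There are $M,c>0$ and, for every large $N\in3\mathbb N$, data with $m_i=1/N$ that satisfy* (H1)–(H3) *with $h=cN^{-1/3}$ and have the following properties. The solution of* (1.1) *exists without collisions for all $t\ge0$, and*
$$\lim_{N\to\infty}\mathcal W_1(f^N(t),f(t))=0\quad\text{for }t<t_*,\qquad\quad\min_i|X_i(t)|\ge N\quad\text{for }t\ge t_*+\tfrac1N.$$

**Remark 1.4.**

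- The basic example of (H3) is $X_i^0=a_i$, $V_i^0=w_0(X_i^0)$. Condition (H2) holds, even with $\gamma=1$, if $\mathcal W_\infty(\mu_0,\rho_0)\le Ch$. Lemma 2.3 provides admissible labels with equal masses for every $\rho_0$ on $\mathbb R^3$. The rate in (1.4) is then $N^{-\gamma/3}$ for any $\gamma<1$.
- In Theorem 1.2, $T$ is any time before the limit solution loses regularity. Each position and velocity may be perturbed by a small fixed multiple of $h$. One can always take $\Psi=\mathrm{id}$. On $\mathbb T^3$, every smooth positive $\rho_0$ admits a choice with $\bar\rho=1$ [Mos65], which gives equal masses.
- The data of Theorem 1.3 converge weakly, are $cN^{-1/3}$-separated, and satisfy $|V_i^0-w_0(X_i^0)|\le CN^{-\gamma/3}$. Hence both the kinetic and the Coulomb part of the modulated energy of [Ser20] vanish in the limit at $t=0$. The theorem proved there has no attractive counterpart.
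- The construction allows $t_*$ to tend to zero with $N$, at the cost of a separation of order $t_*^{2/3}N^{-1/3}$. Thus the separation $N^{-1/3}$ cannot be weakened by any vanishing factor without risking instantaneous loss of all mass.
- Independent random positions violate (H1) with $h\sim N^{-1/3}$. We prove nothing for them, nor for data that are not monokinetic.

### 1.3 Strategy

In [HMS25], the Lipschitz constant of the ambient field is bounded through $\max_i\frac1N\sum_{j\ne i}|X_i-X_j|^{-2}$. Integrating the equation for $V_i-V_j$ shows that distances, and with them this sum, change by bounded factors for a short time. This closes a buckling (continuity) argument. For gravity the relevant sum has exponent $3$ and is of order $\log N$, so the same argument only reaches times of order $(\log N)^{-1/2}$.

To remove the logarithm we use the cancellation in $\nabla K$, which bounds on distances alone do not preserve. We therefore subtract the limit flow and estimate relative displacements in the norm (1.3). This norm requires a strain of at most $(h/r)^\gamma$ at scale $r$, which is summable over dyadic scales. The resulting bound is a discrete form of the classical Schauder estimate for singular integrals. For lattices, local point symmetry makes the consistency error small, as in [GHL90], and the argument closes up to time $T$.

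For Theorem 1.3 we arrange the particles in triples. By the same Lipschitz bound, each triple is a three-body system in a bounded tidal field, uniformly in $N$. We let all triples pass close to triple collision at time $t_*$. McGehee [McG74] discovered that such a passage can produce arbitrarily large velocities.

Section 2 contains the estimates on the field and three auxiliary lemmas, whose proofs are in Appendix A. Section 3 proves the convergence theorems, and Section 4 gives the counterexample.

## 2 Preliminaries

### 2.1 Decomposition of the kernel

On $\mathbb R^3$, the points $Y_t(a_i)$ and the support of $\rho_t$ stay in a fixed ball. We use this section only while $|X_i-Y_t(a_i)|\le1$, so we may cut $K$ off smoothly and radially at a large distance. On $\mathbb T^3$ we use the periodic extension and replace $K$ by $\chi K$. Here $0\le\chi\in C_c^\infty$ is even, equals one near $0$, and satisfies $\sum_{n\in\mathbb Z^3}\chi(\cdot+n)=1$.

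In both cases $K$ becomes an odd, compactly supported kernel on $\mathbb R^3$ with $|\nabla^kK|\le C|x|^{-2-k}$ for $k\le2$. Set
$$\ell=\frac h{2\Lambda},\qquad\kappa=\frac1{8\Lambda}.$$
Let $\varphi$ be a smooth radial function that equals one on $B_1$ and vanishes outside $B_2$. For $r\in2^{\mathbb Z}\ell$, define
$$K_r(x)=K(x)\big(\varphi(x/r)-\varphi(2x/r)\big),\qquad K^\ell=\sum_{r\ge\ell}K_r.$$
Each $K_r$ is odd, is supported in $\{r/2\le|x|\le2r\}$, and satisfies $|\nabla^kK_r|\le Cr^{-2-k}$. Only scales $r\le C$ occur. Moreover, $K^\ell=K$ for $|x|\ge\ell$ and $K^\ell=0$ for $|x|\le\ell/2$.

### 2.2 Estimates on the field

In this subsection we weaken (H1) by allowing labels to coincide. Distinct labels must still be at distance at least $h$. Fix $t\le T$. For $\|\xi\|\le\kappa$, put
$$y_i=Y_t(a_i),\qquad z_i=y_i+\xi_i,\qquad\nu_\xi=\sum_jm_j\delta_{z_j},$$
$$F_i(\xi)=(K^\ell*\nu_\xi)(z_i),\qquad e_i=F_i(0)-(K*\rho_t)(y_i).$$
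Since $|\xi_i-\xi_j|\le\kappa d_{ij}$, we have
$$|z_i-z_j|\ge\frac{3|a_i-a_j|}{4\Lambda}\ge\ell\ \ \text{ if }a_i\ne a_j,\qquad|z_i-z_j|\le\frac\ell4\ \ \text{ if }a_i=a_j.\tag{2.1}$$
Thus $F_i(\xi)$ is exactly the acceleration caused by the particles with a label different from $a_i$. Also, $d_{ij}$ is comparable to $h+|z_i-z_j|$.

By a partition of unity, (H2) extends to all $h\le r\le C$ with a larger constant. Testing it with a bump function gives
$$\sum_{j:\,d_{ij}\le Cr}m_j\le C'r^3\qquad(r\ge\ell).\tag{2.2}$$

**Proposition 2.1.** *Under these assumptions and* (H2),
$$\sum_{r\ge\ell}\|\nabla K_r*\nu_\xi\|_\infty\le C,\tag{2.3}$$
$$\|F(\xi)-F(0)\|\le C\|\xi\|,\tag{2.4}$$
$$\|e\|\le C.\tag{2.5}$$

**Proof.** *Step 1: Proof of* (2.5). Let $g_r=K_r*(\nu_0-\rho_t)$ for $r\ge\ell$. For $k=0,1$, the function $a\mapsto\nabla^kK_r(x-Y_t(a))$ has Lipschitz constant at most $Cr^{-3-k}$. It is supported in a ball of radius $2\Lambda r\ge h$. Hence (H2) applies. Since moreover $K_r$ and $\nabla K_r$ have zero mean, we obtain
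$$|\nabla^kg_r|\le Cr^{1-k}(h/r)^\gamma,\qquad|\nabla^kK_r*\rho_t|\le Cr^{1-k+\alpha}.\tag{2.6}$$
The second bound holds for all $r$. Now
$$e_i=\sum_{r\ge\ell}g_r(y_i)-\sum_{r<\ell}(K_r*\rho_t)(y_i).\tag{2.7}$$
The last sum is $O(h^{1+\alpha})$, and the first is $O(h^\gamma)$. Furthermore,
$$\sum_{r\ge\ell}|g_r(y_i)-g_r(y_j)|\le C\sum_{r\ge\ell}(h/r)^\gamma\min(r,d_{ij})\le Ch^\gamma d_{ij}^{1-\gamma}.$$
Together with (1.3), this proves (2.5).

*Step 2: Proof of* (2.3). Fix $x$ and $r\ge\ell$. If no $z_i$ lies in $B_{2r}(x)$, then $\nabla K_r*\nu_\xi(x)=0$. Otherwise choose such an $i$ and write
$$\nabla K_r*\nu_\xi(x)-\nabla K_r*\nu_0(x-\xi_i)=\sum_jm_j\big(\nabla K_r(x-y_j-\xi_j)-\nabla K_r(x-y_j-\xi_i)\big).$$
A nonzero term requires $|z_j-z_i|\le4r$ or $|y_j-y_i|\le4r$, and therefore $d_{ij}\le Cr$. By (2.2), the sum is at most $Cr^3r^{-4}h^\gamma r^{1-\gamma}$. With (2.6) we get
$$|\nabla K_r*\nu_\xi|\le C\big(r^\alpha+(h/r)^\gamma\big),$$
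which is summable over $\ell\le r\le C$.

*Step 3: Proof of* (2.4). We differentiate $F(\sigma\xi)$ in $\sigma\in[0,1]$. With $z=y+\sigma\xi$, the derivative is $\sum_{r\ge\ell}G^r$, where
$$G^r_i=\sum_jm_j\nabla K_r(z_i-z_j)(\xi_i-\xi_j),\qquad|G_i^r|\le Ch^\gamma r^{1-\gamma}\|\xi\|.$$
This bound controls the first part of the norm. It also controls the contribution of the scales $r\le d_{ik}$ to the difference between indices $i$ and $k$. For $r>d_{ik}$ we use
$$G_i^r-G_k^r=\sum_jm_j\big(\nabla K_r(z_i-z_j)-\nabla K_r(z_k-z_j)\big)(\xi_i-\xi_j)+(\nabla K_r*\nu_{\sigma\xi})(z_k)\,(\xi_i-\xi_k).$$
Only indices with $d_{ij}\le Cr$ enter the sum, so it is bounded by $Cd_{ik}(h/r)^\gamma\|\xi\|$. Summation over $r>d_{ik}$ gives $Ch^\gamma d_{ik}^{1-\gamma}\|\xi\|$. By (2.3), the last term has the same bound after summation. ∎

### 2.3 Auxiliary configurations

**Lemma 2.2.** *Lattice labels satisfy* (H1) *and* (H2) *with $M$ independent of $\varepsilon$. Moreover, $\|e\|\le Ch^\delta$ on $[0,T]$, where $\delta=\alpha(1-\gamma)/3$.*

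**Lemma 2.3.** *Let $\mathbb X=\mathbb R^3$. For large $n$ there are $n$ labels of mass $1/n$ that satisfy* (H1) *and* (H2) *with $h=(n\|\rho_0\|_\infty)^{-1/3}$ and $M$ independent of $n$.*

For $q\in(\mathbb R^3)^3$ we write $|q|^2=\frac13\sum_k|q_k|^2$ and
$$\mathcal F_k(q)=-\frac13\sum_{l\ne k}\frac{q_k-q_l}{|q_k-q_l|^3}.$$

**Lemma 2.4.** *The three-body problem $\ddot q=\mathcal F(q)$ has a collision-free solution on $\mathbb R$ with $\sum_kq_k=0$ and the following properties.*

(a) *As $\tau\to-\infty$, we have $|q_k-q_l|^3/\tau^2\to9/2$ for $k\ne l$, and $|\dot q|=O(|\tau|^{-1/3})$.*

(b) *As $\tau\to+\infty$, we have $\dot q_3\to2U$ for some $U\ne0$. For $x=q_1-q_2$, the Kepler energy $b=\frac12|\dot x|^2-\frac2{3|x|}$ tends to a limit $b_\infty<0$. The angular momentum $J=|x\times\dot x|$ is a positive constant.*

## 3 Proof of Theorems 1.1 and 1.2

**Step 1: *The buckling assumption.*** Let $\xi_i=X_i-Y_t(a_i)$. For Theorem 1.1, we shrink $T$ so that $\Lambda\le2$. Then $\kappa\ge1/16$ and $\|\xi(0)\|\le\kappa/2$. For Theorem 1.2, we take $\theta_0\le\kappa/2$.

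Consider the maximal time interval in $[0,T]$, starting at $0$, on which $\|\xi\|\le\kappa$. There (2.1) excludes collisions and gives (1.5). In particular, the solution continues as long as this bound holds.

**Step 2: *Control of the relative velocities.*** By (2.1),
$$\ddot\xi=F(\xi)-F(0)+e.$$
Integrating and using (2.4), we find
$$\|\dot\xi(t)\|\le\|\dot\xi(0)\|+\int_0^t\big(C\|\xi\|+\|e\|\big)\,dt'.\tag{3.1}$$

**Step 3: *Closing the argument.*** In the setting of Theorem 1.1, (2.5) and (3.1) give
$$\|\dot\xi(t)\|\le M+Ct,\qquad\|\xi(t)\|\le\tfrac1{32}+Mt+Ct^2.$$
The last expression is less than $\kappa$ up to a time $T^*>0$ independent of $N$.

In the setting of Theorem 1.2, Lemma 2.2 and Gronwall's inequality give
$$\|\xi(t)\|+\|\dot\xi(t)\|\le Ce^{CT}(\theta_0+\theta_0^\delta).$$
For small $\theta_0$ this is less than $\kappa$, so the interval is all of $[0,T]$.

**Step 4: *The Wasserstein distance.*** In both cases $|\xi_i|+|\dot\xi_i|\le Ch^\gamma$. The map $(Y_t,\dot Y_t)$ is Lipschitz and sends $\rho_0$ to $f(t)$. Hence
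$$\mathcal W_1(f^N(t),f(t))\le Ch^\gamma+C\,\mathcal W_1(\mu_0,\rho_0).$$
By (H2) with $r=1$ and a partition of unity, $\mathcal W_1(\mu_0,\rho_0)\le Ch^\gamma$. This proves (1.4). ∎

## 4 Proof of Theorem 1.3

**Step 1: *Data at time $t_*$.*** Let $N=3n$, and take the labels $a_p$ and the spacing $h\sim n^{-1/3}$ from Lemma 2.3. The spacing in the statement of the theorem will be a smaller number $h'$. We attach three particles $X_{pk}$, $k=1,2,3$, to each label.

Let $q$ and $U$ be as in Lemma 2.4, and set $c_p=Y_{t_*}(a_p)$. Choose rotations $O_p$ such that
$$c_p-c_{p'},\quad O_pU,\quad O_{p'}U\quad\text{are linearly independent for all }p\ne p'.\tag{4.1}$$
Almost every choice has this property. For a parameter $s\in(0,t_*]$, put
$$\lambda=n^{-1/3}s^{2/3},\qquad\tau=\frac{t-t_*}s,\qquad\langle\tau\rangle=1+|\tau|.$$
We decompose
$$X_{pk}=Y_t(a_p)+\xi_{pk},\qquad\xi_{pk}=\bar\xi_p+\zeta_{pk},\qquad\sum_k\zeta_{pk}=0,\qquad\zeta_p=\lambda O_p(q+\eta_p)(\tau).$$
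We select the solution of (1.1) for which $\bar\xi_p$, $\eta_p$ and their first derivatives vanish at $t=t_*$. In Steps 2 and 3 we follow it backwards. The constants there do not depend on $n$, $s$ or $t_*$.

By Lemma 2.4(a), there are $\epsilon,c>0$ and $\tau_0\ge1$ with the following property. If $\tau\le0$ and $|\eta|\le\epsilon\langle\tau\rangle^{2/3}$, then the mutual distances in $q(\tau)+\eta$ are at least $c\langle\tau\rangle^{2/3}$. If in addition $\tau\le-\tau_0$, they are at least $(2\tau^2)^{1/3}$.

We work on the maximal subinterval of $[0,t_*]$ ending at $t_*$ on which
$$\|\xi\|\le\kappa,\qquad|\eta_p(\tau)|\le\epsilon\langle\tau\rangle^{2/3}\quad\text{for all }p.\tag{4.2}$$
For small $t_*$, both inequalities are strict at $t=t_*$. On this interval, (2.1) gives
$$\ddot X_{pk}=\tfrac1n\mathcal F_k(\zeta_p)+F_{pk}(\xi).$$

**Step 2: *Control of the centres of mass.*** The internal forces cancel on averaging over $k$, so
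$$\ddot{\bar\xi}_p=\frac13\sum_k\big(F_{pk}(\xi)-F_{pk}(0)+e_{pk}\big).$$
This averaging does not increase the norm (1.3). Proposition 2.1 therefore yields
$$\|\dot{\bar\xi}\|\le Ct_*,\qquad\|\bar\xi\|\le Ct_*^2.\tag{4.3}$$

**Step 3: *Control of the triples.*** By (2.3), the field $K^\ell*\nu_\xi$ is uniformly Lipschitz, so $|F_{pk}-F_{pl}|\le C|\zeta_p|$. In the variable $\tau$ this gives
$$|\eta_p''|\le|\mathcal F(q+\eta_p)-\mathcal F(q)|+Cs^2\langle\tau\rangle^{2/3}.$$
The matrix $D\mathcal F$ is symmetric. At a configuration with minimal distance $d$, its quadratic form is bounded in absolute value by
$$\frac19\sum_{k<l}\frac2{d^3}|\eta_k-\eta_l|^2\le\frac2{d^3}|\eta|^2.$$
On $[-\tau_0,0]$, Gronwall's inequality now gives $|\eta_p|+|\eta_p'|\le Cs^2$. For $\tau\le-\tau_0$ we have
$$|\eta_p''|\le\tau^{-2}|\eta_p|+Cs^2|\tau|^{2/3}.$$
Since $\frac83\cdot\frac53>1$, the function $As^2|\tau|^{8/3}$ is a supersolution of the twice integrated inequality when $A$ is large. Using $s\langle\tau\rangle\le2t_*$, we conclude that
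$$|\eta_p|+\langle\tau\rangle|\eta_p'|\le Cs^2\langle\tau\rangle^{8/3}\le Ct_*^2\langle\tau\rangle^{2/3}.$$
In the original variables, for $k\ne l$,
$$c\,h\,(s+t_*-t)^{2/3}\le|\zeta_{pk}-\zeta_{pl}|\le Ch\,(s+t_*-t)^{2/3},\qquad|\dot\zeta_p|\le Ch\,(s+t_*-t)^{-1/3}.\tag{4.4}$$
In particular, $\|\xi\|\le C(t_*^2+t_*^{2/3})$ by (1.3) and (4.3). For small $t_*$, both bounds in (4.2) are strictly improved, so they hold on all of $[0,t_*]$.

As in Step 4 of Section 3, we obtain for $t<t_*$ that
$$\mathcal W_1(f^N(t),f(t))\le Ch^\gamma+Ch(t_*-t)^{-1/3}.$$

**Step 4: *The data at time zero.*** Define new labels and a new spacing by
$$a'_{pk}=a_p+\zeta_{pk}(0),\qquad h'=c\,t_*^{2/3}h.$$
For small $t_*$ we have $|\zeta_{pk}(0)|\le h/4$, and (4.4) gives (H1).

Moving each atom by at most $h$ changes the integral in (H2) by at most $Chr^3\|\nabla\phi\|_\infty$ when $r\ge h$. Radii in $[h',h]$ are covered by the case $r=h$. Thus (H2) holds with a constant depending on $t_*$.

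Let $\|\cdot\|'$ be the norm associated with $a'$ and $h'$. Since $X^0-a'=\bar\xi(0)$ is constant on each triple,
$$\|X^0-a'\|'\le C(h/h')^\gamma\|\bar\xi(0)\|\le Ct_*^{2-2\gamma/3}\le\tfrac1{32}.$$
Finally,
$$V^0_{pk}-w_0(a'_{pk})=\dot{\bar\xi}_p(0)+\dot\zeta_{pk}(0)+\big(w_0(a_p)-w_0(a'_{pk})\big).$$
The first term is bounded in $\|\cdot\|'$ by the same comparison of norms. The other two are of size $O(h')$, with constants depending on $t_*$. This proves (H3), uniformly in $n$ and $s$.

**Step 5: *Ejection.*** We now fix $n$ and let $s\to0$. Constants may depend on $n$, but not on $s$ or on the time $\tau_1$ below.

Measure lengths in units of $\lambda$ and time by $\tau$. Then every body has mass $1/3$. The triples start around the points $c_p/\lambda$, whose mutual distances tend to infinity. Their centres have velocities $O(s/\lambda)$, which tend to zero. Hence, on any bounded $\tau$-interval, triple $p$ converges to $O_pq$ in $C^1$ after translation by $c_p/\lambda$.

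We split each triple into two fragments, the third body and the remaining pair. Let $P_A$ be the centre of mass of a fragment $A$ of triple $p$. Put $U_A=2O_pU$ for the single body, $U_A=-O_pU$ for the pair, and $P_A^0=c_p/\lambda+\tau U_A$. By (4.1), there is $\beta\in(0,|U|]$, independent of $s$, such that
$$|P_A^0-P_B^0|\ge\beta\tau\qquad(A\ne B,\ \tau\ge0).$$
Let $b_p$ and $J_p$ be the Kepler energy and the angular momentum of the pair in triple $p$. Consider the conditions
$$|\dot P_A-U_A|\le\frac\beta4,\qquad|b_p-b_\infty|\le\frac{|b_\infty|}2,\qquad|J_p-J|\le\frac J2.\tag{4.5}$$
Choose $\tau_1$ large and then $s$ small. By Lemma 2.4(b), the conditions (4.5) hold at $\tau_1$ with their right-hand sides halved, and $|P_A-P_A^0|\le\beta\tau_1/4$ there.

As long as (4.5) persists, we have $|P_A-P_A^0|\le\beta\tau/4$. The separation of each pair stays bounded above and below, and its relative velocity stays bounded. Bodies in different fragments are therefore at distance at least $\beta\tau/4$, if $\tau_1$ is large. It follows that
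$$|\ddot P_A|+|\dot b_p|+|\dot J_p|\le C\tau^{-2}.$$
The total change after $\tau_1$ is at most $C/\tau_1$, which improves (4.5) for large $\tau_1$. Hence the solution is global and free of collisions. In the original variables,
$$|X_{pk}(t)-c_p|\ge c\,s^{-1/3}(t-t_*)\qquad\text{for }t\ge t_*+s\tau_1.$$
Taking $s=s(n)$ small enough completes the proof. ∎

## A Proof of Lemmas 2.2, 2.3 and 2.4

**Proof of Lemma 2.2.** Condition (H1) is immediate. Transporting each cell to its centre shows that $\mathcal W_\infty(\mu_0,\rho_0)\le Ch$. Hence (H2) and (2.6) hold with exponent $1$ in place of $\gamma$. This gives
$$|g_r|\le Ch,\qquad|g_r(y_i)-g_r(y_j)|\le Ch\min(1,d_{ij}/r)\le Ch\,(d_{ij}/r)^{1-\gamma}.$$
Let $r_0=h^{1-\alpha/3}$. The scales $r\ge r_0$ in (2.7) contribute to $\|e\|$ at most
$$Ch^{1-\gamma}\log(2/h)+C(h/r_0)^{1-\gamma}\le Ch^\delta.$$

For the smaller scales we use that $K_r$ is odd:
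$$K_r*\nu_0(y_p)=\frac12\sum_{k\in\mathbb Z^3}\big(m_{p+k}K_r(y_p-y_{p+k})-m_{p-k}K_r(y_{p-k}-y_p)\big).$$
Only indices with $|\varepsilon k|\le Cr$ contribute. For these, the regularity of $\bar\rho$ and $Y_t\circ\Psi$ gives
$$|m_{p+k}-m_{p-k}|\le C\varepsilon^3r^\alpha,\qquad|2y_p-y_{p+k}-y_{p-k}|\le Cr^{1+\alpha}.$$
Thus $|K_r*\nu_0(y_p)|\le Cr^{1+\alpha}$. By (2.6) and (1.3), the scales $r<r_0$ contribute at most $Cr_0^{1+\alpha}/h\le Ch^{\alpha/3}$. ∎

**Proof of Lemma 2.3.** Take a cube of side $2^kh$ containing the support of $\rho_0$. List its subcubes of side $h$ in an order in which every dyadic subcube occupies consecutive places. Let $S_j$ be the mass of the first $j$ cubes. Put a label at the centre of cube $j$ whenever $\lfloor nS_j\rfloor>\lfloor nS_{j-1}\rfloor$.

Each cube has mass at most $1/n$, so this produces $n$ labels satisfying (H1). Every dyadic cube $Q$ of side at least $h$ satisfies
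$$|\mu_0(Q)-\rho_0(Q)|\le1/n\le Ch^3.$$

Let $\phi$ be as in (H2), with $\|\nabla\phi\|_\infty=1$. On each dyadic cube of side $2^jh$, let $\phi_j$ be the value of $\phi$ at the centre. We integrate against $\mu_0-\rho_0$.

- The function $\phi-\phi_0$ contributes at most $Chr^3$.
- For $2^jh<r$, the function $\phi_j-\phi_{j+1}$ contributes at most $C\,2^jh\,(r/2^jh)^3h^3=C4^{-j}hr^3$.
- The first $\phi_j$ with $2^jh\ge r$ contributes at most $Crh^3$.

The total is at most $Chr^3$, which proves (H2). ∎

**Proof of Lemma 2.4.** We use the isosceles problem and McGehee's coordinates [McG74, Dev80]. Orbits of this kind belong to the classical picture of triple collision. We give a proof because we need this precise statement for equal masses.

**Step 1: *The isosceles problem.*** Let $x=q_1-q_2$ lie in the horizontal plane, and let $q_3-\frac12(q_1+q_2)=(0,0,\frac{\sqrt3}2y)$. With $r=|x|$ and $D=\frac12\sqrt{r^2+3y^2}$, the equations at zero energy are
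$$\ddot x=-\frac{2x}{3r^3}-\frac x{3D^3},\qquad\ddot y=-\frac y{D^3},\qquad\frac{|\dot x|^2+\dot y^2}2=\frac2{3r}+\frac4{3D}.$$
The quantity $J$ is conserved. If $J\ne0$, the energy relation bounds $r$ from below, so the solution is global and free of collisions.

Put $v_0^2=16/(3\sqrt3)$, so that $v_0<1.76$. Since $|\ddot y|\le v_0^2/(2y^2)$, the quantity $\dot y^2-v_0^2/|y|$ is nondecreasing while $y\dot y>0$. Suppose that, at some time,
$$y\dot y>0,\qquad|y|\dot y^2>v_0^2.\tag{A.1}$$
Then $\dot y$ tends to a nonzero limit, and $b=\frac4{3D}-\frac12\dot y^2$ tends to a negative limit. Thus (A.1) and $J\ne0$ together imply (b).

To continue solutions with $J=0$ through binary collisions, we use the derivative $\partial=r\,d/d\tau$. For every $J$,
$$\partial^2r=\frac23+2br-\frac{r^3}{3D^3},\qquad\partial b=-\frac{r\,\partial r}{3D^3},\qquad\partial y=r\dot y,\qquad\partial\dot y=-\frac{ry}{D^3}.\tag{A.2}$$
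This system is smooth where $D>0$ and does not contain $J$.

**Step 2: *Solutions satisfying* (a).** Write $(r,y)=S(\cos\phi,\sin\phi)$, and set
$$v=S^{1/2}\dot S,\qquad u=S^{3/2}\dot\phi,\qquad\omega=JS^{-1/2},\qquad{}'=S^{3/2}\frac d{d\tau},$$
$$W(\phi)=\frac4{3\cos\phi}+\frac{16}{3\sqrt{1+2\sin^2\phi}}.$$
Then $v^2+u^2+\omega^2/\cos^2\phi=W$, and
$$\phi'=u,\qquad u'=\frac{W_\phi-uv}2-\frac{\omega^2\sin\phi}{\cos^3\phi},\qquad\omega'=-\frac{v\omega}2,\qquad v'=\frac{W-v^2}2.$$
The function $W$ is even. It decreases on $[0,\pi/4]$ from $v_E^2=20/3$ to a nondegenerate minimum $v_L^2=4\sqrt2$, and it increases on $[\pi/4,\pi/2)$. We have $v_L>2.37$ and $v_E<2.59$.

Consider the equilibrium $(\phi,u,\omega,v)=(\pi/4,0,0,-v_L)$ within the energy surface. It is a saddle in $(\phi,u)$ and is repelling in $\omega$. Its unstable manifold is therefore locally a graph over $(\phi,\omega)$.

On this manifold, $\frac d{d\tau}S^{3/2}=\frac32v\to-\frac32v_L$ and $\phi\to\pi/4$ as $\tau\to-\infty$. This gives the limit in (a), and the energy relation gives the bound on $\dot q$.

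Let $\Gamma$ be the branch of the unstable manifold with $\omega=0$ that enters $\{\phi>\pi/4\}$. It suffices to show that $\Gamma$, continued by (A.2), reaches the open condition (A.1). Indeed, nearby orbits on the unstable manifold with $\omega\ne0$ then do so as well.

**Step 3: *The itinerary of $\Gamma$.*** Along $\Gamma$, the function $v$ is nondecreasing. Where $u\ne0$,
$$\frac{dv}{|d\phi|}=\frac12\sqrt{W-v^2}.\tag{A.3}$$
Put $\vartheta=\pi/2-|\phi|$. In the outer sectors $\vartheta\le\pi/4$ we have $W\le\frac3{2\vartheta}+4$. By the Cauchy–Schwarz inequality with weight $\vartheta^{-1/2}$, one passage through such a sector increases $v$ by at most
$$\frac12\int_0^{\pi/4}\sqrt{\frac3{2\vartheta}+4}\;d\vartheta\le\sqrt{\frac\pi4\Big(\frac32+\frac\pi3\Big)}<\frac32.$$

An orbit moving outwards in an outer sector cannot turn, because $u'=W_\phi/2$ points outwards whenever $u=0$. There is also no equilibrium in the open sector. Since $v$ stays bounded, the orbit reaches a binary collision in finite time, with $0<S<\infty$. At a collision, $v=|y|^{-1/2}y\dot y$.

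In particular, $\Gamma$ reaches $\phi=\pi/2$. There $v\ge-v_0$, since otherwise the time-reversed criterion (A.1) would contradict (a).

After the collision, $u$ cannot vanish while $|v|<v_L$. The orbit therefore returns to $\phi=\pi/4$ with $-v_L<v\le3-v_L<0.63$. On $[-\pi/4,\pi/4]$ we have $W\le v_E^2$, so (A.3) shows that $\arcsin(v/v_E)$ increases by at most $\pi/4$. Throughout this sector, therefore,
$$v\le\frac{0.63+v_E}{\sqrt2}<2.28<v_L.$$
Hence $\phi$ decreases monotonically to a second collision at $\phi=-\pi/2$.

**Step 4: *Escape.*** Suppose that $v\le v_0$ at the second collision. Then $|v|\le v_0$ between the two collisions, and so
$$W-v^2\ge\frac4{3\cos\phi}\ge\frac4{3\vartheta}.$$
By (A.3), $v$ increases by at least $\sqrt{2/3}>0.8$ on each of the two end intervals $\vartheta\le1/2$. Consequently $|v|<1$ on the remaining interval, whose length is $\pi-1>2$.

On that interval $W-v^2>4$, so (A.3) forces $v$ to increase by more than $2$. This is a contradiction. Thus $v>v_0$ at the second collision, which is (A.1). ∎
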